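\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\KK}{{\mathbb K}}
\newcommand{\A}{{\sf A}}
\newcommand{\B}{{\sf B}}
\newcommand{\M}{{\sf M}}
\newcommand{\Sm}{{\sf S}}
\newcommand{\bd}{{\bf d}}
\newcommand{\sC}{{\cal C}}
\newcommand{\sD}{{\cal D}}
\newcommand{\sP}{{\cal P}}
\newcommand{\sS}{{\cal S}}
\newcommand{\sT}{{\cal T}}
\newcommand{\sU}{{\cal U}}
\newcommand{\sX}{{\cal X}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\one}{{\bf 1}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Proof}{\noindent{\bf Proof.~~}}
\newcommand{\eproof}{\hfill\rule{2.2mm}{3.0mm}\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
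\newtheorem{defi}{Definition}[section]
\newtheorem{exam}{Example}[section]

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Inflation Matrices of Substitution Delone Sets}\\[1.5\baselineskip]
{\bf ABSTRACT}
\end{center}

Lagarias and Wang showed that a primitive inflation functional equation with expanding matrix $\A$ can have a Delone set solution only if $|\det\A|$ is the Perron eigenvalue of its subdivision matrix. This paper obtains conditions on the individual eigenvalues of $\A$, without assuming finite local complexity. Every eigenvalue is an algebraic integer, which answers a question of Lee and Solomyak. Every conjugate of larger modulus is again an eigenvalue, of at least the same multiplicity. Conversely, every expanding matrix which satisfies these conditions, and the same condition for conjugates of equal modulus, is the inflation matrix of a primitive substitution Delone set family. For diagonalizable matrices the family can be taken to have finite local complexity, which proves a conjecture of Kenyon and Solomyak. The results determine all inflation matrices, apart from a boundary case involving conjugates of equal modulus.

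\section{Introduction}

Substitution Delone sets are discrete models of self-affine structure in $\RR^d$. Lagarias and Wang \cite{LW} introduced them as solutions of a system of equations. The data are an expanding real $d\times d$ matrix $\A$, the {\em inflation matrix}, and finite digit sets $\sD_{ij}\subset\RR^d$.

\paragraph{Inflation Functional Equation.}
{\em Find multisets $\sX=(X_1,\dots,X_n)$ with
\begin{equation}\label{infl}
X_i=\bigvee_{j=1}^n(\A X_j+\sD_{ij}),\qquad 1\le i\le n,
\end{equation}
where $\bigvee$ is union with multiplicity.}

\medskip
We write this as $\sX=\psi(\sX)$. The same data define an adjoint system.

\paragraph{Multi-Tile Functional Equation.}
{\em Find nonempty compact sets $T_1,\dots,T_n$ with
\begin{equation}\label{tile}
\A T_j=\bigcup_{i=1}^n(T_i+\sD_{ij}),\qquad 1\le j\le n.
\end{equation}}

Suppose that the subdivision matrix $\Sm=[\,|\sD_{ij}|\,]$ is primitive. The main theorems of \cite{LW} say that some iterate $\psi^N$ has a Delone solution exactly when the Perron eigenvalue of $\Sm$ equals $|\det\A|$ and the $T_i$ have positive measure. The restriction this places on $\A$ involves only its determinant. We study the question: {\em which expanding matrices are inflation matrices of substitution Delone sets?}

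For tilings of finite local complexity the question goes back to Thurston \cite{Th}, and the expected answer is the following.

\medskip
\noindent{\bf Perron spectrum condition:} {\em Every eigenvalue $\la$ of $\A$ is an algebraic integer, and every conjugate $\ga$ of $\la$ with $|\ga|\ge|\la|$ is an eigenvalue of at least the same multiplicity.}

\medskip
In dimension one this condition is necessary and sufficient, by work of Lind \cite{Li}. Assuming finite local complexity, it was proved necessary by Thurston \cite{Th} for planar similarities and by Kenyon and Solomyak \cite{KS} for diagonalizable $\A$. Kwapisz \cite{Kw} treated all $\A$, with a condition which also takes account of Jordan blocks. Two problems were left open.

(1) {\em Necessity without finite local complexity.} Solutions of \eqref{infl} need not have finite local complexity, because tiles can slide along faults \cite{Ke92,FR}. The proofs just cited then fail at their first step. Lee and Solomyak \cite{LS} asked whether the eigenvalues of $\A$ must even be algebraic integers.

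(2) {\em Sufficiency.} Kenyon and Solomyak \cite{KS} conjectured that every diagonalizable expanding matrix with Perron spectrum is the expansion of a repetitive self-affine tiling of finite local complexity. The survey \cite[\S5.4]{So18} lists this as a conjecture even if $\A$ may be replaced by a power. For planar similarities there is a construction of Kenyon \cite{Ke96}, but as explained in \cite{KS} it yields only high powers of $\A$.

We answer the question in (1) affirmatively and prove the conjecture in (2). We also prove the rest of the Perron spectrum condition without finite local complexity, with one exception. When $|\ga|=|\la|$ our proof needs the powers of $\la$ to have only one eigendirection. We do not know whether this hypothesis can be removed.

In \S2 we state the results. In \S3 we attach to a solution an address function, following Thurston and Kenyon--Solomyak. In our setting this function can be discontinuous.

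In \S4 we show that a group of tiles which can slide against its neighbors is annihilated by a product of directional derivatives. One ingredient is the dilation argument of Kari and Szabados \cite{KSz}. For planar tilings by disks, the relation between sliding and straight faults is due to Kenyon \cite{Ke92b}. In \S5 we use this to control the jumps of the address function, and deduce the necessary conditions.

In \S6 we construct solutions. As in \cite{Ke96}, they are projections of nearly flat surfaces in a lattice. As in \cite{So05}, the tiles are obtained from a locally defined substitution on points. In \S7 we deduce the classification, and \S8 contains examples and the remaining problem.

\paragraph{Notation.}
$B_r(y)$ is the closed ball of radius $r$ about $y$, and $B_r=B_r(0)$. We write $\tau_vf(y)=f(y+v)$ and $\Delta_v=\tau_v-1$, and $\partial_v$ is the directional derivative in the sense of distributions. The algebraic multiplicity of $\mu$ as an eigenvalue of $\A$ is $\mult(\mu)$, which may be zero. A subscript refers to the map induced on an invariant subspace or quotient.

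\section{Definitions and Main Results}

We follow the terminology of \cite{LW}. A multiset is {\em weak Delone} if it is relatively dense and has a bounded number of points, with multiplicity, in each unit ball. A {\em weak Delone solution} is a solution of \eqref{infl} in which each $X_i$ is weak Delone. It is a {\em substitution Delone set family} if each $X_i$ is a Delone set. It is a {\em self-replicating multi-tiling family} if moreover the sets $T_i+x$, $x\in X_i$, tile $\RR^d$. The equation is {\em primitive} if $\Sm$ is primitive.

A tiling has {\em finite local complexity} if it has finitely many patches of each bounded diameter, up to translation. It is {\em repetitive} if the translates of each patch occur in a relatively dense set. Tiles carry their types as labels and need not be connected.

\begin{defi}
{\rm An eigenvalue $\la$ of $\A$ is {\em solitary} if $\A$ has only one complex Jordan block whose eigenvalue is a root of unity times $\la$. It is {\em exceptional} if it is algebraic, is not solitary, and has a conjugate $\ga\ne\la,\bar\la$ with $|\ga|=|\la|$.}
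\end{defi}

In \S5 we prove the following result.

\begin{theorem}[Perron Spectrum Condition]\label{nec}
Let $\psi(\sX)=\sX$ be a primitive inflation functional equation with inflation matrix $\A$, and suppose that some iterate of $\psi$ has a weak Delone solution. Let $\la$ be an eigenvalue of $\A$. Then:
\begin{itemize}
\item[\rm(i)] $\la$ is an algebraic integer.
\item[\rm(ii)] If $\ga$ is a conjugate of $\la$ with $|\ga|>|\la|$, then $\mult(\ga)\ge\mult(\la)$.
\item[\rm(iii)] If $\la$ is solitary, the same holds for conjugates with $|\ga|=|\la|$.
\end{itemize}
\end{theorem}

By \cite[Theorem 6.1]{LW} the hypothesis holds for every primitive substitution tiling with finitely many prototiles up to translation, which is the setting of the question in \cite{LS}. It also holds for every self-affine tile with real digits.

\begin{defi}
{\rm The matrix $\A$ satisfies the {\em block condition} if its eigenvalues are algebraic integers and the following holds for each $r\ge1$. If $\ga$ is conjugate to an eigenvalue $\la$ and $|\ga|\ge|\la|$, then $\A$ has at least as many Jordan blocks of size $r$ for $\ga$ as for $\la$.}
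\end{defi}

This is the Jordan block form of the necessary condition for finite local complexity \cite{Kw}. For diagonalizable $\A$ it coincides with the Perron spectrum condition. In \S6 we prove the following converse.

\begin{theorem}[Realization Theorem]\label{suff}
Let $\A$ be an expanding matrix with Perron spectrum.
\begin{itemize}
\item[\rm(i)] Some primitive inflation functional equation with inflation matrix $\A$ has a solution which is a self-replicating multi-tiling family, and whose tiling is repetitive.
\item[\rm(ii)] If $\A$ satisfies the block condition, in particular if $\A$ is diagonalizable over $\CC$, then the tiling can be chosen to have finite local complexity as well.
\end{itemize}
\end{theorem}

No power of $\A$ or of $\psi$ is taken here. Part (ii) contains the conjecture of \cite{KS}. In \S7 we combine the two theorems.

\begin{theorem}[Classification]\label{class}
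Let $\A$ be an expanding matrix.
\begin{itemize}
\item[\rm(i)] Suppose that $\A$ has no exceptional eigenvalue. Then $\A$ is the inflation matrix of a primitive equation with a weak Delone solution if and only if $\A$ has Perron spectrum.
\item[\rm(ii)] Suppose that some power of $\A$ has no exceptional eigenvalue. This always holds if $d\le3$, or if all eigenvalues are real. Then $\A$ is the inflation matrix of an equation with a weak Delone solution, primitive or not, if and only if some power of $\A$ has Perron spectrum.
\end{itemize}
In both parts the solution can be taken to be a substitution Delone set family.
\end{theorem}

\section{Address Functions}

In \S3 and \S5 we assume the hypothesis of Theorem~\ref{nec}. A {\em tile} $(i,x)$ has type $i$, position $x$ and support $T_i+x$. Its {\em children} are the tiles $(j,\A x+\bd)$ with $\bd\in\sD_{ji}$. Its descendants in generation $m$ form a {\em supertile of order $m$}. We use the following facts from \cite[Theorems 2.4, 5.5, 6.1 and their proofs]{LW}.

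\begin{prop}\label{LWfacts}
Each $T_i$ is the closure of its interior and has boundary of measure zero. The tiles of a supertile have disjoint interiors. For some $N\ge1$ there is a tile which contains $0$ in its interior and is its own descendant in generation $N$. Its supertiles of orders $N,2N,\dots$ increase to a tiling $\sT$ of $\RR^d$ with $\psi^N\sT=\sT$.
\end{prop}

We may replace $N$ by any multiple. By primitivity:
\begin{itemize}
\item[(R)] Every finite patch of $\sT$ or of $\psi\sT$ has a translate in each supertile of sufficiently high order.
\end{itemize}

Fix an eigenvalue $\la$ and a nonzero real-linear map $\pi:\RR^d\to\CC^k$ with $\pi\A={\sf J}\pi$, where ${\sf J}$ is a complex matrix whose only eigenvalue is $\la$. Fix also an embedding $\sigma$ of $\CC$ in a complete valued field $\KK$ such that $\ga:=\sigma(\la)$ has $|\ga|\ge|\la|$. Either $\KK=\CC$ and $\sigma$ is an automorphism, or $\KK$ is non-archimedean and $k=1$. Put
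$$\theta=\sigma\circ\pi:\RR^d\to\KK^k,\qquad \B=\sigma({\sf J}).$$
Then $\theta$ is additive and $\theta\A=\B\theta$. Choose a norm on $\KK^k$ with $\|\B^{-1}\|<1$.

Let $G$ be the set of $y$ such that, for every $m\ge0$, the point $\A^my$ is interior to a tile of $\psi^m\sT$. Let $x_m(y)$ be the position of that tile. The set $G$ has full measure. The {\em address function} is
$$H(y)=\lim_{m\to\infty}\B^{-m}\theta(x_m(y)),\qquad y\in G.$$
Since $x_{m+1}-\A x_m$ is a digit, the limit exists, and it has the following properties.
\begin{itemize}
\item[(H1)] On a tile $(i,x)$ of $\sT$ we have $H(y)=\theta(x)+h_i(y-x)$, where $h_i$ depends only on $i$ and $\|h_i\|\le C_0$.
\item[(H2)] $H$ is continuous on $G$, and $H(\A^Ny)=\B^NH(y)$.
\item[(H3)] On any ball, each of the functions $H(y)$ and $\B H(\A^{-1}y)$ agrees with a translate of the other, up to an additive constant.
\end{itemize}
Property (H3) follows from (R), because $\B H(\A^{-1}y)$ is given by the formula in (H1) on the tiles of $\psi\sT$. In the rest of \S3 and in \S5, the letter $m$ denotes a multiple of $N$.

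\begin{lemma}\label{density}
Let $\varphi=\ell\circ\Delta_{v_1}\cdots\Delta_{v_s}H$, where $s\ge1$ and $\ell$ is linear. If $\varphi(\A^my)\to0$ in measure on bounded sets as $m\to\infty$, then $\varphi=0$ a.e.
\end{lemma}

\Proof
Suppose that $\|\varphi\|>\delta>0$ on a bounded set of positive measure. By (R) and (H1) there is an $m_1$ such that every supertile of order $m_1$ in $\sT$ contains a translate of this set on which $\|\varphi\|>\delta$. For a tile $T$ of $\sT$ and $m\ge m_1$, the set $\A^mT$ is a union of such supertiles. So $\|\varphi(\A^my)\|>\delta$ on a fixed proportion of $T$, a contradiction.
\eproof

A {\em return vector} is the difference of the positions of two tiles of $\sT$ of the same type.

\begin{defi}
{\rm A subspace $V$ is {\em rational} if $\A V=V$ and there is an $\ep>0$ such that every return vector within distance $\ep$ of $V$ lies in $V$.}
\end{defi}

The subspace $\{0\}$ is rational. Let $V_H$ be the set of $v$ for which $\Delta_vH$ is a.e.\ equal to a constant, and call this constant $\Lambda(v)$. The next lemma adapts an argument from \cite[\S3]{KS}.

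\begin{lemma}\label{VH}
The set $V_H$ is a rational subspace. It is spanned by the return vectors it contains, and $\Lambda=\theta$ on these vectors. The map $\Lambda$ is additive and continuous, and $\Lambda\A=\B\Lambda$.
\end{lemma}

\Proof
By (H2), $V=V_H$ is a closed subgroup and $\Lambda$ is a continuous homomorphism. By (H3), $\A V=V$ and $\Lambda\A=\B\Lambda$. The quotient of $V$ by its identity component is discrete and is preserved by a contracting automorphism. So it is trivial, and $V$ is a subspace. If $z=x'-x$ is the return vector of $(i,x)$ and $(i,x')$, then $\Delta_zH=\theta(z)$ on $T_i+x$. Hence $\Lambda(z)=\theta(z)$ when $z\in V$.

Suppose that $z_j\notin V$ are return vectors with $\dist(z_j,V)\to0$. Choose $m_j$ maximal with $\dist(\A^{m_j}z_j,V)\le1$, and let $u_j$ be the component of $\A^{m_j}z_j$ orthogonal to $V$. Then $m_j\to\infty$, and along a subsequence $u_j\to u\notin V$. The function $\Delta_{\A^{m_j}z_j}H$ is constant on a supertile of order $m_j$, and it differs from $\Delta_{u_j}H$ by a constant. By (R), $\Delta_{u_j}H$ is therefore constant on any given ball once $j$ is large. In the limit we get $u\in V$, a contradiction. Thus $V$ is rational.

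Finally let $v\in V$, and choose positions $x_j$ of tiles of type $1$ at bounded distance from $jv$, for $j\ge1$. Their images in $\RR^d/V$ are bounded. So there are pairs $j<j'$, with $j'-j$ arbitrarily large, such that $\dist(x_{j'}-x_j,V)<\ep$. These return vectors lie in $V$, and $(x_{j'}-x_j)/(j'-j)\to v$.
\eproof

\begin{lemma}\label{V0}
If $V_0\subseteq\ker\pi$ is rational, then $\Delta_vH=0$ a.e.\ for all $v\in V_0$.
\end{lemma}

\Proof
Modulo $V_0$, the positions of the tiles of each type form a uniformly discrete set. Hence $\theta$ takes at most $K$ values on the positions of the tiles meeting a coset of $V_0$, with $K$ independent of the coset. By (H1) and (H2), the values of $H$ on a coset lie in $K$ balls of radius $C_0\|\B^{-m}\|$, for every $m$. So there are at most $K$ of them. By continuity, for a.e.\ $y$ we have $H(y+\A^{-m}v)=H(y)$ for all large $m$. This says that $\Delta_vH(\A^my)=0$, and Lemma~\ref{density} applies.
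\eproof

\section{Sliding Tiles}

The results of this section do not use self-affinity. A {\em list} is a finite sequence $\sU=(U_1,\dots,U_r)$ of subspaces, whose order is immaterial. It {\em kills} a function $f$ on an open set $\Omega$ if
$$\partial_{u_1}\cdots\partial_{u_r}f=0\quad\mbox{on }\Omega\qquad\mbox{for all }u_j\in U_j.$$
Equivalently, $\Delta_{u_1}\cdots\Delta_{u_r}f(y)=0$ for a.e.\ $y$ such that the parallelepiped spanned at $y$ by the $u_j$ lies in $\Omega$. This property is preserved if we add members to the list or shrink its members.

\begin{lemma}\label{join}
If $(U_1,\dots,U_r)$ and $(U_1',\dots,U_s')$ kill $f$, then so does
$$(U_1+U_1',\dots,U_1+U_s',U_2,\dots,U_r).$$
Hence so does their {\em join}, the list of all the sums $U_i+U_j'$.
\end{lemma}

\Proof
Expand $\prod_j(\partial_{v_j}+\partial_{v_j'})$, where $v_j\in U_1$ and $v_j'\in U_j'$. Each term either has a factor from $U_1$ or equals $\prod_j\partial_{v_j'}$.
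\eproof

\begin{lemma}\label{dil}
Let $t^{(j)}=(t_1^{(j)},\dots,t_s^{(j)})$ tend to $0$ in $(\RR^e)^s$, where $e\ge1$ and each $t^{(j)}$ has distinct entries. There are nonzero vectors $w_1,\dots,w_r$, depending only on this sequence, with the following property. Let $g_1,\dots,g_s$ be bounded measurable integer-valued functions, and suppose that $\sum_a g_a(y-t_a^{(j)})$ is a.e.\ constant on an open ball $\Omega$ for each large $j$. Then $\partial_{w_1}\cdots\partial_{w_r}g_a=0$ on $\Omega$ for every $a$.
\end{lemma}

\Proof
Integer combinations of translations form an integral domain $\ZZ[\RR^e]$. For every $j_0$, the vectors $(\tau_{-t_a^{(j)}})_a$ with $j\ge j_0$ have rank $s$ over its fraction field. Indeed, suppose that $\sum_aq_a\tau_{-t_a^{(j)}}=0$ for all $j\ge j_0$. The differences $t_a^{(j)}-t_b^{(j)}$ are nonzero and tend to $0$, so they eventually avoid any finite set. For large $j$ the summands thus have disjoint supports, and all $q_a$ vanish.

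Take a nonzero $s\times s$ determinant formed from these vectors, and multiply it by $\Delta_v$ for a small $v\ne0$. We obtain $p=\sum_wc_w\tau_w\ne0$ with $\sum|c_w|\le L:=2\cdot s!$, supported in a ball $B_\delta$, where $\delta\to0$ as $j_0\to\infty$. By Cramer's rule $pg_a=0$. This identity and the ones below hold a.e.\ on $\Omega$ outside an $O(\delta)$-neighborhood of its boundary.

We now argue as in \cite{KSz}. Let $b$ be a positive integer bounding the $|g_a|$, and put $p^{[i]}=\sum_wc_w\tau_{iw}$. For a prime $l>Lb$ we have $p^{[l]}\equiv p^l\pmod l$. So $p^{[l]}g_a$ is divisible by $l$, and it is smaller than $l$ in modulus, so it vanishes. Iterating, we get $p^{[1+iq]}g_a=0$ for $q=(Lb)!$ and $0\le i<L$.

Fix $w_0$ in the support of $p$, and write $\prod_{w\ne w_0}(X-\tau_{qw})=\sum_i\alpha_iX^i$. Then
$$\sum_i\alpha_i\,p^{[1+iq]}=c_{w_0}\tau_{w_0}\prod_{w\ne w_0}(\tau_{qw_0}-\tau_{qw}).$$
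Hence $\prod_{w\ne w_0}\Delta_{q(w-w_0)}\,g_a=0$. Let $j_0\to\infty$ along a subsequence on which the number of factors is constant and the directions of the vectors $w-w_0$ converge. These directions do not depend on the $g_a$. Dividing by $\prod q|w-w_0|$ and passing to the limit gives the result.
\eproof

Now let $f_1,\dots,f_s$ be bounded measurable integer-valued functions on $\RR^d$. Let $Z$ be a set of vectors $t=(t_1,\dots,t_s)\in(\RR^d)^s$ such that
$$\sum_{a=1}^sf_a(y-t_a)=1\qquad\mbox{for a.e. }y\in B_1.$$
For $I\subseteq\{1,\dots,s\}$ put $f_{I,t}(y)=\sum_{a\in I}f_a(y-t_a)$. We say that $t$ {\em splits off $I$ modulo $V$} if $t_a-t_b\notin V$ whenever $a\in I$ and $b\notin I$.

\begin{prop}\label{slide}
For every proper subspace $V$ there are an $\ep>0$ and a list $\sU$, with no member contained in $V$, such that the following holds. If $t\in Z$, $|t|<\ep$, and $t$ splits off $I$ modulo $V$, then $\sU$ kills $f_{I,t}$ on the interior of $B_\ep$.
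\end{prop}

\Proof
We use induction on $\dim V$. Call a list {\em good} if it has the stated killing property for some $\ep\le1$. The list $(\{0\})$ is good. Let $(U_1,\dots,U_r)$ be good, with $U_1\subseteq V$. We show that $U_1$ can be replaced by finitely many subspaces strictly containing it, so that the list remains good. Since dimensions are bounded, finitely many such replacements give the required list.

Suppose first that $U_1\ne V$. A set split off modulo $V$ is split off modulo $U_1$. So the list which the induction hypothesis provides for $U_1$ is good, and none of its members lies in $U_1$. Now apply Lemma~\ref{join}.

Suppose next that $U_1=V$. For a partition $\sC$ of $\{1,\dots,s\}$, let $Z_\sC$ be the set of $t\in Z$ for which $\sC$ consists of the classes of the relation $t_a-t_b\in V$. Such a $t$ splits off exactly the unions of classes. It suffices to treat one partition and its classes $C\in\sC$, since we can then concatenate the new members obtained for the different partitions. We may assume that $0$ is in the closure of $Z_\sC$, for otherwise we decrease $\ep$.

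Let $P=\Delta_{u_2}\cdots\Delta_{u_r}$, where $u_j\in U_j$ and $\sum|u_j|<\ep/4$. For each class $C$ fix an index in $C$, and let $t_C$ be the corresponding entry of $t$. For $t\in Z_\sC$ with $|t|<\ep/4$, the function
$$g_{C,t}(y)=Pf_{C,t}(y+t_C)=\sum_{a\in C}Pf_a\bigl(y-(t_a-t_C)\bigr)$$
is $V$-invariant on $B_{\ep/2}$. For a.e.\ $y\in B_{\ep/4}$ it therefore equals its average over $y+(V\cap B_{\ep/4})$. The shifts $t_a-t_C$ lie in $V$. So this average differs by $O(|t|/\ep)$ from the corresponding average of $\sum_{a\in C}Pf_a$, uniformly in the $u_j$.

But $g_{C,t}$ is integer-valued. Hence there is an $\ep'\in(0,\ep/16)$, independent of the $u_j$, such that on $B_{\ep/4}$ the function $g_{C,t}=g_C$ is the same for all $t\in Z_\sC$ with $|t|<\ep'$. For these $t$, the sum
$$\sum_{C\in\sC}g_C(y-t_C)=P1$$
is constant on $B_{\ep/8}$.

Regard the $g_C$ as functions on a ball in $V^\perp$. Fix a sequence in $Z_\sC$ tending to $0$, and apply Lemma~\ref{dil} to the projections of the vectors $(t_C)_{C\in\sC}$, whose entries are distinct. We get nonzero $w_1,\dots,w_l\in V^\perp$, independent of the $u_j$, such that $(V+\RR w_1,\dots,V+\RR w_l)$ kills each $g_C$ inside $B_{\ep/8}$. This list then kills $Pf_{C,t}$ inside $B_{\ep/16}$. As the small vectors $u_j$ were arbitrary, these subspaces may replace $U_1$.
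\eproof

\section{Perron Spectrum Condition}

We return to the setting of \S3. For a set $\sS$ of tiles of $\sT$, let $\one_\sS$ be the indicator function of their union.

\begin{defi}
{\rm The set $\sS$ is {\em $R$-separated at $y$} if $\|\theta(x-x')\|>R$ whenever $x$ and $x'$ are the positions of two tiles containing $y$, the first in $\sS$ and the second not. A list is {\em tame} if, for some $R$, it kills $\one_\sS$ near $y$ whenever $\sS$ is $R$-separated at $y$.}
\end{defi}

The empty list is not tame, and the join of two tame lists is tame. Suppose that $\sS$ is $(2C_0+1)$-separated at $y$, and let $\Omega$ be an open ball about $y$ which meets only tiles containing $y$. By (H1), the values of $H$ in $\Omega$ on $\sS$ and off $\sS$ are at distance at least $1$. Therefore
\begin{equation}\label{cut}
\one_\sS=f\circ H\quad\mbox{on }\Omega\cap G
\end{equation}
for some $1$-Lipschitz function $f:\KK^k\to\RR$ with bounded support.

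Let $E_\la\subseteq\RR^d$ be the invariant subspace belonging to the eigenvalues of modulus $|\la|$.

\begin{lemma}\label{tame}
After $N$ is replaced by a multiple, there is a tame list whose members are $\A^N$-invariant subspaces of $E_\la$, none contained in $\ker\pi$.
\end{lemma}

\Proof
For $y\in\RR^d$, let $(i_a,x_a)$, $1\le a\le s$, be the tiles meeting $B_1(y)$. Here $s\le K$ for a constant $K$. There are finitely many sequences of types. For each of them the vectors $(x_a-y)_a$ form a bounded set $Z^*$.

At each point $x^*$ of the closure of $Z^*$, apply Proposition~\ref{slide} with $f_a=\one_{T_{i_a}+x_a^*}$, $Z=Z^*-x^*$ and $V=\ker\pi$. By compactness, finitely many of the resulting neighborhoods cover $Z^*$. Concatenate all their lists to form a list $\sU_0$, and let $R_0$ be the largest of the finitely many numbers $\|\theta(x_a^*-x_b^*)\|$.

If $t_a-t_b\in\ker\pi$, then $\theta(x_a-x_b)=\theta(x_a^*-x_b^*)$. So $\sU_0$ kills, near $y$, the indicator function of each class of the equivalence relation generated by $\|\theta(x_a-x_b)\|\le R_0$. A set which is $KR_0$-separated at $y$ agrees near $y$ with a union of such classes. Thus $\sU_0$ is tame, and none of its members lies in $\ker\pi$.

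Since $\|\B^{-1}\|<1$, the following holds for large $R$. If $\sS$ is $R$-separated at $y$, then the set of its descendants in generation $N$ is $R$-separated at $\A^Ny$. Hence $\A^{-N}\sU$ is tame whenever $\sU$ is. In particular the join of the lists $\A^{-jN}\sU_0$, $0\le j\le L$, is tame. Its members have the form
$$\sum_{j=0}^L\A^{-jN}U_{\iota(j)},\qquad U_{\iota(j)}\in\sU_0.$$
By van der Waerden's theorem, if $L$ is large then every map $\iota$ is constant on a progression of $d$ terms with some difference $q\le L$. By the Cayley--Hamilton theorem, the corresponding partial sum is invariant under $\A^{qN}$. It does not lie in $\ker\pi$, because $\A\ker\pi=\ker\pi$.

Shrink each member to this partial sum, and replace $N$ by $L!\,N$. Finally intersect each member with $E_\la$. This does not change its image under $\pi$, which vanishes on the invariant complement of $E_\la$.
\eproof

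\begin{lemma}\label{bound}
If $(U_1,\dots,U_r)$ is tame, there is a constant $C$ such that
$$|\Delta_{u_1}\cdots\Delta_{u_r}(f\circ H)|\le C\,{\rm Lip}(f)\quad\mbox{a.e.}$$
for every Lipschitz function $f:\KK^k\to\RR$ and all $u_j\in U_j$ with $|u_j|\le1$.
\end{lemma}

\Proof
Let $R$ be the constant of tameness. At most $K'$ tiles meet any ball of radius $r+1$. Divide them into the classes of the equivalence relation generated by $\|\theta(x-x')\|\le R$. Each class is $R$-separated at every point of the ball, so the list kills its indicator function inside the ball. By (H1), $f\circ H$ differs on the ball by at most $(K'R+C_0)\,{\rm Lip}(f)$ from a linear combination of these indicator functions.
\eproof

The next proof shows that a jump of $H$ persists along an entire affine subspace.

\begin{prop}\label{strict}
If $|\ga|>|\la|$, then $V_H\not\subseteq\ker\pi$.
\end{prop}

\Proof
Delete members from the list of Lemma~\ref{tame} for as long as it remains tame. Let $(U_1,\dots,U_r)$ be the result, so that $r\ge1$. We show that $\Delta_wH=0$ a.e.\ for all $w\in U_1$.

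The list $(U_2,\dots,U_r)$ is not tame. So there are a point $y_0$ and a set $\sS$, which is $(2C_0+1)$-separated at $y_0$, such that this list does not kill $\one_\sS$ on any neighborhood of $y_0$. Let $\sP$ be the patch of tiles containing $y_0$. Take $\Omega$ and $f$ as in \eqref{cut}, and let $\Omega'$ be the concentric ball of half the radius. There are $u_j\in U_j$ with $\partial_{u_2}\cdots\partial_{u_r}\one_\sS\ne0$ on $\Omega'$. Put $P_\eta=\Delta_{\eta u_2}\cdots\Delta_{\eta u_r}$, which is the identity if $r=1$. For all small $\eta>0$, the integer-valued function $P_\eta\one_\sS$ is nonzero on a subset of $\Omega'$ of positive measure.

Let $\sP+z$ be any translate of $\sP$ in $\sT$, and put $f_z(c)=f(c-\theta(z))$. By (H1),
\begin{equation}\label{one}
|P_\eta(f_z\circ H)|\ge1\quad\mbox{on a subset of $\Omega'+z$ of positive measure.}
\end{equation}

Let $w\in U_1$. We have $f_z(H(y))=(f_z\circ\B^{-m})(H(\A^my))$. Divide $\A^mw$ into at most $1+|\A^mw|$ equal steps of length at most $1$, and apply Lemma~\ref{bound} to $f_z\circ\B^{-m}$. If $\eta|\A^mu_j|\le1$ for all $j$, this gives
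$$|\Delta_wP_\eta(f_z\circ H)|\le C\,\|\B^{-m}\|\,(1+|\A^mw|)\quad\mbox{a.e.}$$
The right side tends to $0$ as $m\to\infty$, since $w\in E_\la$ and $|\ga|>|\la|$. Choose $m$ so that it is less than $1$, and then choose $\eta$ small. By \eqref{one}, $f_z\circ H$ is nonzero at some point of $G\cap(\Omega+z+w)$. It is also nonzero at some point of $G\cap(\Omega+z)$.

The support of $f$ is bounded, and by (R) the translates of $\sP$ are relatively dense. So there are constants $R_1$ and $C_1$ with the following property. For all $y\in\RR^d$ and $w\in U_1$ there are points $y_1\in G\cap B_{R_1}(y)$ and $y_2\in G\cap B_{R_1}(y+w)$ with $\|H(y_1)-H(y_2)\|\le C_1$.

Apply this to $\A^my$ and $\A^mw$, and rescale by $\A^{-m}$. We obtain points of $G$ tending to $y$ and to $y+w$, at which the values of $H$ differ by at most $C_1\|\B^{-m}\|$. By continuity, $H(y)=H(y+w)$ whenever $y,y+w\in G$.
\eproof

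\begin{prop}\label{equal}
Suppose that $\KK=\CC$, that $|\ga|=|\la|$ and $\ga\ne\la,\bar\la$, and that $\la$ is solitary. If $V_0\subseteq\ker\pi$ is rational, then $V_H\ne V_0$.
\end{prop}

\Proof
The map $\pi$ factors through $\RR^d/V_0$, so $\la$ is an eigenvalue on this quotient. Let $W/V_0$ be the real line or plane spanned by the real and imaginary parts of an eigenvector. Give it a norm $|\cdot|_*$ with $|\A w|_*=|\la|\,|w|_*$. Since $\la$ is solitary, $\A^N$ has only one eigendirection for $\la^N$ on the quotient. So $U+V_0\supseteq W$ for every $\A^N$-invariant subspace $U\not\subseteq\ker\pi$.

The list $(V_0)$ is tame, by \eqref{cut} and Lemma~\ref{V0}. Joining it with the list of Lemma~\ref{tame} shows that a list $(W,\dots,W)$ is tame. An indicator function which is polynomial along a segment is constant there, so $(W)$ is tame. Apply Lemma~\ref{bound} to real-linear functions $f$, and use Lemma~\ref{V0}. This gives
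\begin{equation}\label{lip}
\|\Delta_wH\|\le C(1+|w|_*)\quad\mbox{a.e.},\qquad w\in W.
\end{equation}

Let $F\subseteq\CC^k$ be the complex span of all the values of $\Delta_wH$, $w\in W$. By (H3) it is $\B$-invariant. It suffices to show that $F=0$, for then $W\subseteq V_H$. Suppose not. Choose a linear functional $\ell$ which is nonzero on $F$ and satisfies $\ell\B=\ga\ell$ on $F$, and put $g=\ell\circ H$. Then
$$\Delta_wg(y)=\ga^{-m}\Delta_{\A^mw}g(\A^my),\qquad w\in W.$$
Letting $m\to\infty$ and using \eqref{lip}, we get $|\Delta_wg|\le C'|w|_*$. So the derivatives $\partial_wg$, $w\in W$, form a finite-dimensional subspace of $L^\infty$.

For $v\in\RR^d$ and $w\in W$ we have
$$\Delta_v\Delta_wg(\A^my)=\Delta_{\A^{-m}v}\bigl[\ga^m\Delta_{\A^{-m}w}\,g\bigr](y).$$
The bracket is an average of small translates of $\ga^m\partial_{\A^{-m}w}\,g$. These functions stay in a bounded part of the finite-dimensional space, because $|\ga|=|\la|$. By continuity of translation, the right side tends to $0$ in $L^1_{\rm loc}$. Lemma~\ref{density} now shows that $\Delta_v\Delta_wg=0$ a.e., for every $v$.

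So $\Delta_wg$ is a constant $L(w)$. The map $L:W/V_0\to\CC$ is real-linear and nonzero, and $L\A=\ga L$ by (H3). Hence $\ga\in\{\la,\bar\la\}$, a contradiction.
\eproof

\noindent{\bf Proof of Theorem~\ref{nec}.}
(i) Suppose that $\la$ is not an algebraic integer. Then ${\mathbb Q}(\la)$ has a non-archimedean absolute value for which $\la$ has size greater than $1$. We may take a $p$-adic one if $\la$ is algebraic, and the one given by the degree if $\la$ is transcendental. Raise it to a power so that the size of $\la$ exceeds $|\la|$. Extend it to $\CC$, let $\KK$ be the completion, and let $\sigma$ be the inclusion. Let $\pi:\RR^d\to\CC$ be a left eigenvector for $\la$.

The map $\Lambda$ is continuous from a connected space to a totally disconnected one, so it is zero. By Lemma~\ref{VH}, $\pi$ vanishes on a spanning subset of $V_H$. This contradicts Proposition~\ref{strict}.

(ii) and (iii). We may assume that $\ga\ne\la,\bar\la$. Let $\sigma$ be an automorphism of $\CC$ with $\sigma(\la)=\ga$. Let $V_0$ be a rational subspace of maximal dimension subject to
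\begin{equation}\label{ineq}
\mult_{V_0}(\ga)\ge\mult_{V_0}(\la).
\end{equation}
One exists, since $\{0\}$ qualifies. It suffices to show that $k=\mult(\la)-\mult_{V_0}(\la)$ is zero.

Suppose that $k>0$. Let $\pi$ be the quotient map to $\RR^d/V_0$, followed by the spectral projection of $(\RR^d/V_0)\otimes\CC$ onto its generalized $\la$-eigenspace, which we identify with $\CC^k$. Put $V=V_H$. By Lemma~\ref{V0}, $V\supseteq V_0$ and $\Lambda$ vanishes on $V_0$. By Proposition~\ref{strict} or Proposition~\ref{equal}, $V\ne V_0$.

The return vectors in $V$ span $V$. So their images under $\pi$ span a complex space of dimension $\mult_{V/V_0}(\la)$. The same is true of their images under $\Lambda=\sigma\circ\pi$, because $\sigma$ preserves the rank of a matrix. On the other hand, $\Lambda$ extends to a complex-linear map on $(V/V_0)\otimes\CC$ which intertwines $\A$ with $\B$. The only eigenvalue of $\B$ is $\ga$, so this map has rank at most $\mult_{V/V_0}(\ga)$. Therefore
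$$\mult_{V/V_0}(\ga)\ge\mult_{V/V_0}(\la).$$
Thus the rational subspace $V$ also satisfies \eqref{ineq}, contrary to the maximality of $V_0$.
\eproof

\section{Construction of Self-Replicating Multi-Tilings}

Call $\A$ {\em realizable} if it is the inflation matrix of a primitive equation with $0\in\sD_{11}$, such that the descendants of the single point $0\in X_1$ form a substitution Delone set family. Such a family is irreducible, with a generating cycle of period $1$. By \cite[Theorem 7.1]{LW} it is therefore a self-replicating multi-tiling family. Its tiling is repetitive, since each patch lies in a supertile.

\begin{prop}\label{elem}
Let $\M$ be an integer matrix preserving a splitting $\RR^\nu=E\oplus F$. Suppose that $\A=\M|_E$ is expanding, and that every eigenvalue on $F$ is smaller in modulus than every eigenvalue on $E$. Then $\A$ is realizable, with a tiling of finite local complexity.
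\end{prop}

\Proof
Write $x=x_E+x_F$, and say that $x$ lies {\em over} $x_E$. Choose Euclidean norms on $E$ and $F$, and numbers $\alpha>1>\beta>0$, such that $|\A y|\ge\alpha|y|$ on $E$ and $|\M z|\le\alpha\beta|z|$ on $F$. Choose $c$ so that every point of $\RR^\nu$ is within $c$ of a point of $\ZZ^\nu$ in both components.

\medskip
{\em Step 1: Sheets.} A {\em sheet} is a set of the form
$$Y(g)=\{x\in\ZZ^\nu:\ |x_F-g(x_E)|\le2c\},$$
where $g:E\to F$ is $1$-Lipschitz. A sheet has a point over every ball of radius $c$. If two points of a sheet satisfy $|x_E-x'_E|\le\rho$, then $|x_F-x'_F|\le\rho+4c$. So, up to translation by $\ZZ^\nu$, sheets have finitely many patterns over balls of a given radius centered at their points.

For $Y=Y(g)$, let $s_Y(y)$ be the mean of $x_F$ over the points of $Y$ lying over $B_c(y)$. Then $|s_Y-g|\le3c$. Let $\kappa$ be a smooth probability density on $E$, supported in a ball $B_{R_0}$, and so spread out that
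$$\beta':=\beta\,(1+3c\|\nabla\kappa\|_1)<1.$$
Define
$$g_Y(y)=\M\,(\kappa*s_Y)(\A^{-1}y),\qquad \Phi Y=Y(g_Y).$$
The function $g_Y$ is $\beta'$-Lipschitz, so $\Phi Y$ is a sheet. We have $\Phi(Y+x)=\Phi Y+\M x$ for $x\in\ZZ^\nu$. The value $g_Y(\A y)$ depends only on the part of $Y$ over $B_{R_1}(y)$, where $R_1=R_0+c$.

\medskip
{\em Step 2: Cells.} Call $x'\in\Phi Y$ a {\em successor} of $x\in Y$ if $|x'_E-\A x_E|\le c\|\A\|$. Every point of $Y$ has a successor, and every point of $\Phi Y$ is a successor. Let $K_x$ be the set of limits of $\A^{-m}x^{(m)}_E$ along the chains of successors $x=x^{(0)},x^{(1)},\dots$, where $x^{(m)}\in\Phi^mY$. It is compact and lies within $c_1=c\|\A\|/(\alpha-1)$ of $x_E$. Moreover
\begin{equation}\label{K}
\A K_x=\bigcup\,\{K_{x'}:\ x'\mbox{ is a successor of }x\}.
\end{equation}
The union of the sets $K_x$, $x\in Y$, is closed, and it is dense by \eqref{K}. So these sets cover $E$, possibly with overlaps.

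Choose $R_2$ with $\alpha(R_2-R_1)\ge R_2+c\|\A\|$. If two sheets agree over $B_{R_2}(x_E)$, then their images under $\Phi$ agree over $B_{R_2}(x'_E)$ for each successor $x'$ of $x$. By induction, $K_x$ depends only on the part of $Y$ over $B_{R_2}(x_E)$.

Remove all the boundaries $\partial K_x$ from $E$. This leaves a dense open set. Partition it by putting two points together when they lie in exactly the same sets $K_x$. The closures of the parts are the {\em cells} of $Y$. They tile $E$, and each has diameter at most $2c_1$ and is the closure of its interior. By \eqref{K}, the sets $K_{x'}$ containing $\A y$ determine the sets $K_x$ containing $y$. Hence the image under $\A$ of a cell of $Y$ is a union of cells of $\Phi Y$.

Fix $R\ge R_2+3c_1$ with $R/\alpha+R_1\le R$. Then:
\begin{itemize}
\item[(L)] Sheets which agree over $B_R(y)$ have the same cells containing $y$.
\end{itemize}
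In particular there are finitely many cells up to translation.

\medskip
{\em Step 3: Marked tiles.} A {\em marked tile} is a finite union $T$ of cells of a sheet $Y$, together with its {\em mark}, the part of $Y$ over the closed $R$-neighborhood of $T$. The group $\ZZ^\nu$ acts on marked tiles by translation. There are finitely many orbits of marked tiles of bounded diameter. The mark determines $g_Y$ on the $R$-neighborhood of $\A T$.

The {\em core} of $\A T$ is the set of points at distance greater than $R$ from the complement of $\A T$. Let $g'$ be a $1$-Lipschitz function equal to $g_Y$ outside the core. By (L), the sheets $Y(g')$ and $\Phi Y$ have the same cells at all points not interior to $\A T$. So $\A T$ is also a union of cells of $Y(g')$. To {\em substitute} $T$, we choose such a $g'$, group these cells into tiles, and mark them by $Y(g')$. The choices are made once for each orbit, and a translation of $T$ by $x$ translates the result by $\M x$.

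We claim that if the tiles of a finite patch are all marked by one sheet $Y$, then the tiles obtained by substituting them are again all marked by one sheet. Modify $g_Y$ on all the cores at once. The resulting function is locally $1$-Lipschitz, hence $1$-Lipschitz. The core of one tile does not meet the $R$-neighborhood of another. So the sheet of this function induces all the new marks.

\medskip
{\em Step 4: The substitution rule.} Let $Y_0=Y(0)$. The function $|g_{Y_0}|$ is bounded by a constant $c_2$. Choose $\rho$ so large that $\rho_1=\rho+2c_1+R$ satisfies $\rho_1+c_2+R<\alpha\rho$. The {\em seed} $T_*$ is the union of the cells of $Y_0$ which meet $B_\rho$, marked by $Y_0$. Its mark lies over $B_{\rho_1}$. Choose $\rho_2$ with $2c+\beta'\rho_2\le\rho_2-\rho_1$, and put $\rho_3=\rho_2+c+R+1$. There are three cases.

(a) {\em $T=T_*$.} The function equal to $0$ on $B_{\rho_1}$ and to $g_{Y_0}$ outside $B_{\rho_1+c_2}$ is $1$-Lipschitz. Extend it to a $1$-Lipschitz function $g'$ by Kirszbraun's theorem. The ball $B_{\rho_1+c_2}$ lies in the core, since $\A T_*\supseteq B_{\alpha\rho}$. By (L), the sheet $Y(g')$ contains the marked tile $T_*$ in its original position. The children are $T_*$ and the remaining single cells in $\A T_*$.

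(b) {\em $T$ is not a translate of the seed, and $\A T$ contains no ball of radius $\rho_3$.} Take $g'=g_Y$. The only child is $\A T$.

(c) {\em $T$ is not a translate of the seed, and $\A T$ contains a ball $B_{\rho_3}(y)$.} Choose $x\in\Phi Y$ over $B_c(y)$. For $y'$ outside $B_{\rho_2}(x_E)$ we have
$$|g_Y(y')-x_F|\le2c+\beta'|y'-x_E|\le|y'-x_E|-\rho_1.$$
So the function equal to $x_F$ on $B_{\rho_1}(x_E)$ and to $g_Y$ outside $B_{\rho_2}(x_E)$ is $1$-Lipschitz. Extend it to $g'$ as before. The children are the translate of the seed by $x$ and the remaining single cells in $\A T$.

\medskip
{\em Step 5: Conclusion.} As types we take the orbits of the descendants of the seed, with the seed as type $1$. A single cell passes through case (b) only a bounded number of times before it produces a translate of the seed. So the descendants have bounded diameters, and there are finitely many types. Every type descends from type $1$ and has a descendant of type $1$, and the seed is its own child. Hence the subdivision matrix is primitive.

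Choose a representative of each type, taking $T_*$ for type $1$. Let the digits be the $E$-components of the lattice vectors which carry the representatives to the children. The supports of the representatives then satisfy \eqref{tile}. The supertiles of $T_*$ increase, and they exhaust $E$ because $T_*\supseteq B_\rho$. So the positions of their tiles form a substitution Delone set family generated by $0\in X_1$.

By Step 3, each supertile of $T_*$ is marked by a single sheet. Thus two tiles at bounded distance are translates of their representatives by lattice vectors whose difference is bounded. This is finite local complexity.
\eproof

\begin{lemma}\label{skew}
If $\A_1$ and $\A_2$ are realizable, then so is every matrix
$$\A=\begin{pmatrix}\A_1&{\sf C}\\0&\A_2\end{pmatrix}.$$
If ${\sf C}=0$, finite local complexity is preserved.
\end{lemma}

\Proof
Let $\sX^1$ and $\sX^2$ be the two families. Take pairs of types, and the digit sets $\sD^1_{i'i}\times\sD^2_{j'j}$. The subdivision matrix is a Kronecker product of primitive matrices, so it is primitive. Every point of $\sX^2$ has a unique parent and descends from $0\in X_1^2$. So we can define $\phi(j,y)$ for $y\in X_j^2$ by
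$$\phi(1,0)=0,\qquad \phi(j',\A_2y+\bd)=\A_1\phi(j,y)+{\sf C}y\quad(\bd\in\sD^2_{j'j}).$$
The descendants of the origin then form the sets
$$X_{(i,j)}=\{(x+\phi(j,y),\,y):\ x\in X_i^1,\ y\in X_j^2\},$$
with multiplicity one. These are Delone sets, being translates of $X_i^1$ stacked over the points of $X_j^2$. If ${\sf C}=0$, they are products.
\eproof

\noindent{\bf Proof of Theorem~\ref{suff}.}
Let $q\in\ZZ[X]$ be monic and irreducible, and let $r\ge1$ and $\rho>1$. Call a real matrix {\em elementary} if, for some such data, it has one Jordan block of size $r$ for each root of $q$ of modulus at least $\rho$, and no other blocks. Proposition~\ref{elem}, applied to the companion matrix of $q^r$, shows that elementary matrices are realizable with finite local complexity.

(ii) Under the block condition, for each $q$ and $r$, the number of blocks of size $r$ at a root of $q$ is a nondecreasing function of the modulus of that root. So $\A$ is similar over $\RR$ to a direct sum of elementary matrices. Now apply Lemma~\ref{skew} with ${\sf C}=0$.

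(i) We use induction on $d$. Let $q$ be the minimal polynomial of an eigenvalue. By the Perron spectrum condition, the roots of $q$ which are eigenvalues are exactly those of modulus at least some $\rho>1$. Choose one eigenvector for each of them, compatibly with complex conjugation. They span the complexification of a real invariant subspace $V$, on which $\A$ is elementary. On $\RR^d/V$ the multiplicities of these roots are all lowered by one, so the quotient again has Perron spectrum. The induction hypothesis and Lemma~\ref{skew} complete the proof.
\eproof

\section{Classification of Inflation Matrices}

\noindent{\bf Proof of Theorem~\ref{class}.}
Part (i) follows at once from Theorems~\ref{nec} and~\ref{suff}. We prove (ii).

Suppose that $\A^N$ has Perron spectrum. Let $(X_i)$ be the family which Theorem~\ref{suff} provides for $\A^N$, with digit sets $\sD_{ij}$. The Delone sets $X_{(i,l)}=\A^lX_i$, $0\le l<N$, satisfy
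$$X_{(i,l)}=\A X_{(i,l-1)}\quad(l\ge1),\qquad X_{(i,0)}=\bigvee_j(\A X_{(j,N-1)}+\sD_{ij}).$$
This is an inflation functional equation with matrix $\A$.

Conversely, let $\sX$ be a weak Delone solution of any equation with matrix $\A$. Let $\sD^m_{ij}$ be the digit multisets of $\psi^m$. A translate of $\sD_{ij}^m$ is contained in $X_i$. So these multisets have a uniformly bounded number of points in each unit ball. They lie in $\A^mB_R$ for a fixed $R$, whence $\|\Sm^m\|=O(|\det\A|^m)$. On the other hand, every point of $\sX$ in $\A^mB_1$ descends in $m$ steps from a point in a fixed ball. By relative density, $\|\Sm^m\|\ge c|\det\A|^m$ for large $m$, with $c>0$. So $\Sm$ has spectral radius $|\det\A|$.

It follows that, for all multiples $N$ of some integer, $\Sm^N$ has a primitive principal submatrix with Perron eigenvalue $|\det\A|^N$. Restrict $\psi^N$ to the corresponding types. The restricted equation has no repeated digit, since by primitivity a repeated digit would give unbounded multiplicities. It satisfies the Perron eigenvalue condition, and its iterated digit sets have a uniformly bounded number of points in each unit ball. By \cite[Theorems 5.5 and 6.1]{LW}, some iterate of it has a weak Delone solution.

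The absence of exceptional eigenvalues is inherited by powers. So we may choose $N$ such that $\A^N$ has none, and Theorem~\ref{nec} shows that $\A^N$ has Perron spectrum.

It remains to check the hypothesis when $d\le3$ or all eigenvalues are real. In both cases every eigenvalue which is not solitary has a real power, so we may assume that it is real. Ferguson \cite{Fe} proved that if an irreducible integer polynomial has exactly $l$ roots on a circle about $0$, one of them real, then it is a polynomial in $X^l$. So every conjugate of a real algebraic number with the same modulus is a root of unity times that number. A further power of $\A$ therefore has no exceptional eigenvalue.
\eproof

\section{Examples}

\begin{exam}(Matrices not excluded by their determinant)
{\rm The matrices ${\rm diag}(t,4/t)$, $1<t<4$, all have determinant $4$. By Theorem~\ref{nec}, only countably many of them are inflation matrices of primitive substitution Delone sets. In particular $t=3/2$ and transcendental $t$ do not occur. The matrix ${\rm diag}(3-\sqrt2,\,(3+\sqrt2)^2)$ has algebraic integer eigenvalues, and its determinant $7(3+\sqrt2)$ is a Perron number. It is excluded by Theorem~\ref{nec}(ii), since $3+\sqrt2$ is not an eigenvalue.}
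\end{exam}

\begin{exam}(A matrix which occurs only without finite local complexity)
{\rm The matrix
$$\begin{pmatrix}3+\sqrt2&1&0\\0&3+\sqrt2&0\\0&0&3-\sqrt2\end{pmatrix}$$
fails the block condition. Kenyon and Solomyak \cite{KS} conjectured that it is not the expansion of a self-affine tiling of finite local complexity, and this follows from \cite{Kw}. It has Perron spectrum, so by Theorem~\ref{suff} it is the inflation matrix of a primitive substitution Delone set family. Thus Theorem~\ref{nec} cannot be strengthened to the block condition.}
\end{exam}

\begin{exam}(Powers are needed in the imprimitive case)
{\rm Let $\A=[\sqrt2]$. The sets $X_1=\ZZ$ and $X_2=\sqrt2\,\ZZ$ satisfy $X_2=\A X_1$ and $X_1=\A X_2+\{0,1\}$. Here $\A^2$ has Perron spectrum and $\A$ does not.}
\end{exam}

The following question is what remains of the classification.

\medskip
\noindent{\it Problem.} Does Theorem~\ref{nec}(iii) hold when $\la$ is not solitary? In particular, is $\sqrt2\,{\sf I}$ the inflation matrix of a primitive substitution Delone set family in $\RR^2$? By \cite{KS}, a repetitive tiling with this expansion could not have finite local complexity.

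\end{document}
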